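\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\En}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\sA}{\mathsf A}
\newcommand{\tA}{\widetilde{\mathsf A}}
\newcommand{\bA}{\mathbf A}
\newcommand{\X}{\mathbf X}
\newcommand{\Y}{\mathbf Y}
\newcommand{\W}{\mathbf W}
\newcommand{\az}{A^{(0)}}
\newcommand{\phiz}{\phi^{(0)}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Scattering from infinity in the energy space]{Scattering from infinity for massive Maxwell-Klein-Gordon equations in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

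\begin{abstract}
We solve the scattering from infinity problem for the massive Maxwell-Klein-Gordon system on $\R^{3+1}$ for all scattering data of finite energy, with no condition on their size, regularity, decay or charge. In the radial gauge, every free solution of finite energy is the limit in the energy norm of a global nonlinear solution. Existence was previously known for small, regular and decaying data. In the forward direction, every finite energy solution has scattering data as a weak limit, and the convergence is strong exactly when these data carry all of the energy. For regular data of any size we also construct solutions with an explicit logarithmic phase and a rate of convergence.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the long time behavior of the massive Maxwell-Klein-Gordon (mMKG) system on $\R^{3+1}$,\footnote{The metric is $\mathrm{diag}(-1,1,1,1)$, and repeated indices are summed. The size $|\cdot|$ of a spacetime tensor is the Euclidean one.}
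\begin{equation}\label{mMKG}
\pa^\nu F_{\mu\nu}=J_\mu:=\Im(\phi\,\overline{D_\mu\phi}),\qquad D^\mu D_\mu\phi=\phi,
\end{equation}
where $D=\pa+iA$ and $F=dA$. Gauge transformations act by $(A,\phi)\mapsto(A-d\psi,e^{i\psi}\phi)$. We identify $F$ with the pair $E_i=F_{0i}$, $B=\curl\bA$, where $\bA=(A_1,A_2,A_3)$. The conserved energy and charge are
\[
\En=\frac12\int_{\R^3}|\phi|^2+|D\phi|^2+|E|^2+|B|^2\,dx,\qquad \mathbf q_0=\frac1{4\pi}\int_{\R^3}J_0\,dx.
\]

Global existence is due to Eardley-Moncrief \cite{EM} for regular data and to Klainerman-Machedon \cite{KM} at the energy level (see \cite{BMS,ST} for positive mass). Decay was proved for small data by Psarelli \cite{Ps} and, outside a light cone, by Klainerman-Wang-Yang \cite{KWY}. Fang-Wang-Yang \cite{FWY} allowed a large Maxwell field together with a small scalar field.

The work closest to ours is that of Chen \cite{Chen}. He showed that for small localized data the scalar field behaves like a free wave with a logarithmic phase, and that the charge is concentrated at timelike infinity. He also constructed solutions from small scattering data which have at least five derivatives and decay at prescribed rates. We show that the backward problem can be solved under the single assumption of finite energy.

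\subsection{Main results}
Write $z=(t,x)$ and $r=|x|$. For $r<t$ put $\tau=\sqrt{t^2-r^2}$, $y=x/t$ and $\Gamma=t/\tau=(1-|y|^2)^{-1/2}$. The measure on the unit hyperboloid is $dH=\Gamma^4dy$.

By \emph{scattering data} we mean two complex functions $a_\pm(y)$ on the unit ball and a solution $G$ of the source-free Maxwell equations, such that
\begin{equation}\label{data}
\En_\infty:=\int\Gamma\,(|a_+|^2+|a_-|^2)\,dH+\frac12\|G(0)\|_{L^2}^2<\infty.
\end{equation}
The pairs $a_\pm$ are in one-to-one correspondence with the finite energy solutions of $\Box u=u$, through
$u\sim\tau^{-3/2}(e^{i\tau}a_++e^{-i\tau}a_-)$; see Section \ref{secfree}. We call $\Y=(u,\pa u,G)$ the \emph{free state} of the data.

By a \emph{finite energy solution} we mean a global solution given by the theorem of Klainerman-Machedon (Theorem \ref{KM} below). As in the forward analysis of \cite{Chen}, the phase correction is the integral of the potential along rays. We define the phase and the \emph{state} of the solution by
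\begin{equation}\label{state}
\Theta(z)=\Theta[A](z)=\int_0^1z^\mu A_\mu(sz)\,ds,\qquad \X=(e^{i\Theta}\phi,\ e^{i\Theta}D\phi,\ F).
\end{equation}
Thus $\X$ is $(\phi,D\phi,F)$ written in the radial gauge $z^\mu A_\mu=0$. A smooth change of gauge only multiplies its first two entries by a constant phase. We use the real inner product of $L^2(\R^3)$, so that $\|\X(t)\|_{L^2}^2=2\En$ and $\|\Y(t)\|_{L^2}^2=2\En_\infty$.

\begin{thm}[Asymptotics]\label{thm1}
For every finite energy solution there are unique scattering data whose free state $\Y$ satisfies $\la\X(t)-\Y(t),\W(t)\ra\to0$ as $t\to\infty$, for every free state $\W$. Moreover,
\[
\lim_{t\to\infty}\|\X(t)-\Y(t)\|_{L^2}^2=2(\En-\En_\infty).
\]
\end{thm}

Our main result is that all scattering data occur, and with strong convergence.

\begin{thm}[Scattering from infinity]\label{thm2}
For any $(a_+,a_-,G)$ satisfying \eqref{data}, there is a finite energy solution of \eqref{mMKG} on $\R^{3+1}$ such that
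\[
\|e^{i\Theta}\phi-u\|_{L^2}+\|e^{i\Theta}D\phi-\pa u\|_{L^2}+\|F-G\|_{L^2}\to0\qquad\text{as }t\to\infty.
\]
\end{thm}

\begin{remark}
The hypothesis \eqref{data} is also necessary, by conservation of energy. In \cite[Theorem 2]{Chen} the amplitudes are of size $\varepsilon(1-|y|^2)^\alpha$ with $\alpha\geq7/4$, and the radiation field of the potential is of size $\varepsilon\la r-t\ra^{-1+\gamma}$ with $\gamma<1/2$. For such power laws, finite energy means $\alpha>3/4$ and $\gamma<3/2$, with any $\varepsilon$.
\end{remark}

The homogeneous potential and the charge formula of \cite{Chen} persist at this regularity. Let $\rho=|a_-|^2-|a_+|^2$ and $n=n(y)=\Gamma(1,y)$. We superpose the Lorenz gauge potentials of uniformly moving charges:
\begin{equation}\label{AC}
A^C_\mu=\int A^n_\mu\,\rho\,dH,\qquad A^n_\mu(z)=-\frac{n_\mu}{4\pi\sqrt{(n^\nu z_\nu)^2+z^\nu z_\nu}},\qquad F^C=dA^C\qquad(t>0).
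\end{equation}

\begin{prop}\label{prop1}
If $\En=\En_\infty$, as is the case for the solutions of Theorem \ref{thm2}, then $\mathbf q_0=\frac1{4\pi}\int\rho\,dH$, and $t^2(F-G)(t,t\,\cdot)\to F^C(1,\cdot)$ in $\mathcal D'(\R^3)$.
\end{prop}

For regular data we can prescribe a profile which does not involve the unknown potential, as in \cite[Theorem 2]{Chen}. Let $\sigma(y,y')$ be the distance on the unit hyperboloid. Fix a smooth $\chi$ with $\chi(s)=1$ for $s\le1/2$ and $\chi(s)=0$ for $s\ge1$. For a potential $A^{Lin}$ of $G$, set
\begin{gather*}
U(y)=-\frac1{4\pi}\int\coth\sigma(y,y')\,\rho(y')\,dH(y'),\\
\az=A^{Lin}+A^C,\qquad
\phiz=\chi(\Gamma^3/t)\,\tau^{-\frac32}e^{iU\ln\tau-i\Theta[A^{Lin}]}\big(e^{i\tau}a_++e^{-i\tau}a_-\big).
\end{gather*}

\begin{thm}[Explicit profiles of any size]\label{thm3}
Let $a_\pm$ be smooth for $|y|<1$ and let $A^{Lin}$ be smooth. Assume that for some constant $C_*$, not necessarily small,
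\[
|(1-|y|^2)^{|I|}\pa_y^Ia_\pm|\le C_*(1-|y|^2)^{\frac74}\quad(|I|\le2),\qquad |G|\le C_*\la t+r\ra^{-1}\la t-r\ra^{-1}\quad(t\ge0).
\]
Then there is a finite energy solution which in a suitable gauge on $\{t>0\}$ equals $(\az+v,\phiz+w)$, where
\[
\|\nabla v\|_{L^2}+\|dv\|_{L^2}+\|w\|_{L^2}+\|D\phi-(\pa+i\az)\phiz\|_{L^2}\le C\,t^{-\frac23}(\ln t)^2,\qquad t\ge2.
\]
\end{thm}

Here the remainder is of lower order than the Coulomb field, whose $L^2$ norm is a multiple of $t^{-1/2}$.\footnote{The phase correction is the same for $a_+$ and $a_-$, as gauge covariance requires. In the arXiv version of \cite{Chen} it is printed with opposite signs.}

\begin{remark}
We do not prove uniqueness in Theorems \ref{thm2} and \ref{thm3}. We also do not decide whether $\En=\En_\infty$ for every solution, which would be asymptotic completeness. Our estimates are in energy norms, and they do not replace the pointwise estimates of \cite{Chen} for small data.
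\end{remark}

\subsection{Related works}
For the massless system, see \cite{CKL} for asymptotics, \cite{He} for the backward problem, and \cite{DMWY} for large scattering data. The construction in \cite{Chen} builds on \cite{LS,CL}. Modified scattering for massive Dirac fields coupled to waves is studied in \cite{FST,HIS,Bo}. Modified wave operators for large data in weighted spaces were constructed by Ginibre-Velo \cite{GV} for the Maxwell-Schr\"odinger system. Shen-Wu \cite{SW} recently did so for long range Schr\"odinger equations, treating low and high frequencies separately, as we do for Theorem \ref{thm3}. Xie \cite{Xie} proved modified scattering for the defocusing Hartree equation with large weighted initial data.

We borrow several ideas. Solving a final value problem by weak compactness and a conservation law is Nakanishi's method for short range Schr\"odinger equations \cite{Na}. Defining the radiation as a weak limit is also standard in the short range case, see \cite{Tao}. The radial gauge \cite{Cr} was used in \cite{EM}. Herdegen \cite{Her} observed, for a Dirac field in an external potential, that no phase correction is needed when $z^\mu A_\mu$ vanishes asymptotically. We also use Alinhac's ghost weight \cite{Al}, and a relative energy in the spirit of \cite{Da}.

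\subsection{Idea of proof}
\subsubsection{Asymptotics}
We test the solution against regular free solutions and show that the pairings converge, using only bounds given by the energy. For the Maxwell field the flux through null cones suffices. For the scalar field there are two difficulties. First, the charge density is only bounded in $L^1$, so the longitudinal part of the potential can be singular. We remove its small scales by a gauge transformation which tends to the identity. Second, the energy bounds the term $A^\mu A_\mu$ only by $\tau^{-1}$, which is not integrable. We gain a power of $\tau$ for the part generated by $F-G$, and the part generated by $G$ is integrable by a Morawetz estimate.

\subsubsection{Scattering from infinity}
We prescribe the state at a large time $T$. Since $\Theta(T)$ depends on the whole past of the solution, this is a fixed point problem, which we solve by Schauder's theorem. The forward estimates are uniform, so a weak limit as $T\to\infty$ has the prescribed scattering data. Its energy is at most $\En_\infty$, and this forces strong convergence.

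In Theorem \ref{thm3} the linearized coupling is critical, with a large coefficient. We gain a power of $t$ because the linearized current is almost parallel to the rays, so that conservation of charge controls its low frequencies.

\section{Notations, Preliminaries}
We write $\nabla$ for the gradient on $\R^3$, $\mathcal P$ for the projection onto divergence-free fields, and $\dot H^1$ for the space of $L^6$ functions with gradient in $L^2$. With $\mathbf J=(J_1,J_2,J_3)$, the Maxwell equations read
\begin{equation}\label{maxwell}
\pa_tE=-\curl B+\mathbf J,\qquad\pa_tB=\curl E,\qquad\dv E=J_0,\qquad\dv B=0.
\end{equation}

\subsection{Hyperboloidal coordinates}
For $r<t$ we have $z=\tau n(y)$ and $dx\,dt=\tau^3d\tau\,dH$. The metric is $-d\tau^2+\tau^2h$, where $h$ is the hyperbolic metric:
\begin{equation}\label{klein}
h^{ij}=\Gamma^{-2}(\delta^{ij}-y^iy^j),\qquad \triangle_y=h^{ij}\pa_{y^i}\pa_{y^j}-2\Gamma^{-2}y^i\pa_{y^i}.
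\end{equation}
The operators $\nabla_y$, $d_y$, $\dv_y$ refer to $h$. The function $-\frac1{4\pi}\coth\sigma$ is a fundamental solution of $\triangle_y$, and $\triangle_y\sigma=2\coth\sigma$.

We use geodesic balls $\B_k$ centered at $y=0$, of radius $R_0+k$, for $0\le k\le3$. On them $\Gamma\le C$, and constants may depend on $R_0$. For $1$-forms we have the interior elliptic estimate
\begin{equation}\label{elliptic}
\|\beta\|_{H^1(\B_1)}\lesssim\|d_y\beta\|_{L^2(\B_2)}+\|\dv_y\beta\|_{L^2(\B_2)}+\|\beta\|_{L^1(\B_2)}.
\end{equation}

\subsection{The radial gauge}
For smooth $A$, differentiating \eqref{state} gives
\begin{equation}\label{radial}
\sA_\mu:=A_\mu-\pa_\mu\Theta=\int_0^1sz^\nu F_{\nu\mu}(sz)\,ds.
\end{equation}
Since $z^\mu\sA_\mu=0$, inside the cone $\sA$ is a family $\sA(\tau)$ of $1$-forms in $y$. It satisfies $\sA(0)=0$ and $F=d\tau\wedge\pa_\tau\sA+d_y\sA$. For $\Phi=\tau^{3/2}e^{i\Theta}\phi$, the Klein-Gordon equation and the Gauss law become
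\begin{equation}\label{hyp}
\pa_\tau^2\Phi+\Phi=\tau^{-2}\big((\nabla_y+i\sA)^2+\tfrac34\big)\Phi,\qquad
\pa_\tau\dv_y\sA=\tau^2J_\tau=\tau^{-1}\Im(\Phi\overline{\pa_\tau\Phi}).
\end{equation}

\subsection{Free fields}\label{secfree}
For $b=(b_+,b_-)\in C_c^\infty(|y|<1)$ let $w_b=\tau^{-3/2}(e^{i\tau}b_++e^{-i\tau}b_-)$. Then $\|(\Box-1)w_b\|_{L^2}\lesssim t^{-2}$. Hence there is a unique free solution $u_b$ with
\begin{equation}\label{ub}
\|u_b-w_b\|_{L^2}+\|\pa(u_b-w_b)\|_{L^2}\lesssim t^{-1}.
\end{equation}
Letting $t\to\infty$, its energy is $\int\Gamma(|b_+|^2+|b_-|^2)\,dH$. By stationary phase \cite[Section 7.2]{Ho}, every solution whose Cauchy data have Fourier transforms in $C_c^\infty$ is of the form $u_b$. So $b\mapsto u_b$ extends to an isometry onto the finite energy solutions, which is the correspondence used above. The free states form a Hilbert space, and their inner product does not depend on $t$.

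\begin{lem}\label{morawetz}
Let $G$ be a free Maxwell field of finite energy, and define $\sA^G$ by \eqref{radial} with $F=G$. Then $\dv_y\sA^G=0$ and
\[
\int_0^\infty\tau^{-2}\|\sA^G(\tau)\|_{H^1(\B_1)}^2\,d\tau\lesssim\|G(0)\|_{L^2}^2.
\]
\end{lem}
\begin{proof}
By density we may take $G$ smooth. The first claim follows from \eqref{hyp}. Let $Q$ be the energy-momentum tensor of $G$, which is conserved and traceless. Let $S=z^\mu\pa_\mu$ and $L=\pa_t+\pa_r$. Then $I(t)=\int_{r<t}Q(\pa_t,S)\,dx$ satisfies
\[
t^{-1}I'(t)=\int_{r=t}Q(L,L)\le2\int_{r=t}Q(L,\pa_t)=\frac d{dt}\int_{r<t}|G|^2dx.
\]
Hence $\int_0^\infty t^{-2}I\,dt=\int_0^\infty t^{-1}I'\,dt\le\|G(0)\|_{L^2}^2$. Since $Q(\pa_t,S)\ge\frac12(t-r)|G|^2$, this bounds
\[
\int_0^\infty\|\pa_\tau\sA^G\|_{L^2(\B_2)}^2+\tau^{-2}\|d_y\sA^G\|_{L^2(\B_2)}^2\,d\tau.
\]
Hardy's inequality in $\tau$ and \eqref{elliptic} finish the proof.
\end{proof}

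\subsection{The Coulomb field}
In the rest frame of $n$ we have $A^n=dt/(4\pi r)$. Thus $F^n=dA^n$ has the current $J^n_\mu=-\Gamma^{-1}n_\mu\delta(x-ty)$, and
\begin{equation}\label{Fn}
|A^n|\lesssim\Gamma|x-ty|^{-1},\qquad|F^n|\lesssim\Gamma|x-ty|^{-2},
\end{equation}
where $y$ and $\Gamma$ are those of $n$. Under \eqref{data} the integrals \eqref{AC} therefore converge in $L^1_{loc}$, and $F^C$ has the current $J^\infty=\tau^{-3}\rho\,d\tau$, supported in $r\le t$. Substituting $t=\tau\cosh\sigma$ and $r=\tau\sinh\sigma$ in the rest frame, we find inside the cone
\begin{equation}\label{ACin}
A^C=-U\frac{d\tau}\tau+\beta^C,\qquad\beta^C=\frac1{4\pi}\int d_y\sigma(y,y')\rho(y')\,dH(y'),\qquad\triangle_yU=\rho,\quad\dv_y\beta^C=-2U.
\end{equation}

\section{The existence results}
\subsection{The Cauchy problem}
Cauchy data in the Coulomb gauge are quadruples
\[
(\phi,D_t\phi,\bA,E)\in H^1\times L^2\times\dot H^1\times L^2,\qquad\dv\bA=0,\quad\dv E=\Im(\phi\overline{D_t\phi}).
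\]
They determine $A_0=-\triangle^{-1}\dv E$, $\pa_t\bA=\mathcal PE$ and $\pa_t\phi$. We use the following known result. The mass term is treated in \cite{BMS}, and for uniqueness see also \cite{MN}.

\begin{thm}[\cite{KM}]\label{KM}
Such data determine a unique global solution with $\dv\bA=0$, $\pa A\in C(\R;L^2)$, $\phi\in C(\R;H^1)\cap C^1(\R;L^2)$ and $\Box\bA,\Box\phi\in L^1_{loc}(\R;L^2)$. Its energy is conserved. It depends continuously on the data, and higher regularity persists. In particular it is a limit of smooth solutions in the energy norm, locally uniformly in time.
\end{thm}

We have $\|A\|_{L^6}\lesssim\|\nabla A\|_{L^2}\le\|F\|_{L^2}$, and $\|\phi\|_{L^6}\lesssim\|D\phi\|_{L^2}$ by the diamagnetic inequality. So the energy controls $\pa\phi$ in $L^2$, $J$ in $L^1\cap L^{3/2}$, and $\pa_tA_0=-\triangle^{-1}\dv\mathbf J$ in $L^2\cap L^3$. Minkowski's inequality in \eqref{state} and \eqref{radial} leads in both cases to $\int_0^1s^{-1/2}ds$. Using also $\pa_i\Theta=A_i-\sA_i$, we get
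\begin{equation}\label{theta}
\|\sA(t)\|_{L^2(r<t)}+\|\Theta(t)\|_{L^6(r<t)}+\|\nabla\Theta(t)\|_{L^2(r<t)}\le C_0\,t\sqrt\En
\end{equation}
with an absolute constant $C_0$. Here $\sA$ is measured in Cartesian components on the time slice.

\begin{lem}\label{weak}
Suppose that the Cauchy data of a sequence of finite energy solutions converge weakly at one time. Then at every time $t$ their Cauchy data converge weakly to those of the solution with the limiting data. Moreover $\Theta_k(t)\to\Theta(t)$ in $L^2_{loc}$ and $\X_k(t)\rightharpoonup\X(t)$.
\end{lem}
\begin{proof}
The energies are bounded, and constants below depend on that bound. The equations are
\[
\Box\bA=-\mathcal P\Im(\phi\overline{\nabla\phi})+\mathcal P(|\phi|^2\bA),\qquad
\Box\phi=\phi-2i\bA\cdot\nabla\phi+2iA_0\pa_t\phi+i(\pa_tA_0)\phi+A^\mu A_\mu\phi.
\]
For an interval $I$ with $|I|\le1$ let $N(I)=\|(\Box\bA,\Box\phi)\|_{L^1(I;L^2)}$. The null form estimates of \cite[Section 2]{KM} give
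\[
\|\bA\cdot\nabla\phi\|_{L^2(I\times\R^3)}+\|\mathcal P\Im(\phi\overline{\nabla\phi})\|_{L^2(I\times\R^3)}\lesssim(1+N(I))^2.
\]
Also $\|A_0\|_{L^\infty}\lesssim\|J_0\|_{L^1\cap L^{8/5}}\lesssim1+\|\phi\|_{L^8}$, and $\|\phi\|_{L^8(I\times\R^3)}\lesssim1+N(I)$ by the Strichartz inequality. The other terms are bounded in $L^\infty L^2$. Thus
\[
|I|^{-1/2}N(I)\le\|(\Box\bA,\Box\phi)\|_{L^2(I\times\R^3)}\lesssim(1+N(I))^2.
\]
By continuity, $N(I)\le1$ on intervals of a fixed small length. So $(\Box\bA_k,\Box\phi_k)$ is bounded in $L^2_{loc}(\R;L^2)$.

By the Arzel\`a-Ascoli theorem, along a subsequence $(A_k,\phi_k)$ converges in $C_{loc}(\R;L^p_{loc})$ for $p<6$, and $(\pa_t\bA_k,\pa_t\phi_k)$ converges weakly at each time. The limit solves \eqref{mMKG} and has $\Box\bA,\Box\phi\in L^2_{loc}(\R;L^2)$. Hence it lies in the class of Theorem \ref{KM}, and uniqueness shows that the whole sequence converges. Since $\|A_k(st,s\,\cdot)\|_{L^6}\lesssim s^{-1/2}$, dominated convergence in \eqref{state} gives the claim for $\Theta_k$. The claim for $\X_k$ follows.
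\end{proof}

\subsection{Energy flux}
\begin{lem}\label{flux}
A finite energy solution satisfies, for integrable $g\ge0$,
\begin{equation}\label{ghost}
\int_0^\infty\!\!\int g(t-r)|\phi|^2\,dx\,dt\le2\En\|g\|_{L^1(\R)}.
\end{equation}
If it is smooth, then for $\tau\ge1$, with norms over $\B_3$ and constants depending only on $R_0$ and a bound for $\En$,
\begin{gather}
\|\Phi\|_{L^2}+\|\pa_\tau\Phi\|_{L^2}\lesssim1,\qquad\|\dv_y\sA\|_{L^1}\lesssim\ln(2\tau),\qquad\|\pa_\tau\dv_y\sA\|_{L^1}\lesssim\tau^{-1},\label{flux1}\\
\|\sA\|_{L^2}+\|d_y\sA\|_{L^2}+\tau\|\pa_\tau\sA\|_{L^2}\lesssim\tau^{1/2}.\label{flux2}
\end{gather}
The bound \eqref{flux2} holds for all $\tau>0$.
\end{lem}
\begin{proof}
We may assume that the solution is smooth. The energy density $e$ satisfies $\pa_te=\dv P$, where $P_i=\Re(D_i\phi\overline{D_t\phi})+(E\times B)_i$ and $|P|\le e-\frac12|\phi|^2$. Multiplying by $\int_{-\infty}^{t-r}g$ and integrating gives \eqref{ghost}.

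Integrating $\pa_te=\dv P$ between a hyperboloid and a later time slice gives $\int(e+y\cdot P)\Gamma\tau^3dH\le\En$. On $\B_3$ we have $e+y\cdot P\gtrsim e$. This bounds $\Phi$, $\pa_\tau\Phi$, $\pa_\tau\sA$ and $d_y\sA$, and then $\sA$ by integration from $\tau=0$. The bounds for $\dv_y\sA$ follow from \eqref{hyp}, because
\[
\int_0^1\tau^2\|J_\tau\|_{L^1(\B_3)}d\tau\lesssim\int_0^Ct^{-1}\|\phi\|_{L^2(r<t)}\|D\phi\|_{L^2}\,dt\lesssim\int_0^C\|\phi\|_{L^6}\|D\phi\|_{L^2}\,dt\lesssim1.\qedhere
\]
\end{proof}

\section{Asymptotics}
In this section all solutions and free fields have energy at most $M$, and constants may depend on $M$.

\subsection{The Maxwell field}
For $\zeta=(\zeta^E,\zeta^B)\in C_c^\infty(\R^3;\R^6)$ let $K^\zeta$ be the free Maxwell field with $K^\zeta(1)=(\mathcal P\zeta^E,\mathcal P\zeta^B)$. These fields are dense among free Maxwell fields. Put $\zeta_\lambda=\lambda^{-3/2}\zeta(\cdot/\lambda)$, and define the weak seminorm
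\[
[F]_t=\sup\big\{|\la F(t),\zeta_t\ra|:\ \zeta\in C_c^\infty(|x|<1),\ \|\zeta\|_{C^2}\le1\big\}\lesssim\|F(t)\|_{L^2}.
\]

\begin{lem}\label{lemmax}
For $0<t_1\le t_2$ we have $|\la F,K^\zeta\ra(t_2)-\la F,K^\zeta\ra(t_1)|\le C_\zeta t_1^{-1/2}$. Consequently there is a free field $G_\infty$ such that $\la F-G_\infty,K\ra\to0$ for all free fields $K$. For any free field $G$ and all $t,T>0$,
\[
[F-G_\infty]_t\lesssim t^{-1/2},\qquad[F-G]_t\lesssim t^{-1/2}+\|(F-G)(T)\|_{L^2}.
\]
\end{lem}
\begin{proof}
Let $\|\zeta\|_{C^2}\le1$, and let constants depend on the radius of its support. Then $|\mathcal P\zeta|+|\nabla\mathcal P\zeta|\lesssim\la x\ra^{-3}$, and Kirchhoff's formula gives
\begin{equation}\label{Kdecay}
|K^\zeta|\lesssim\la t+r\ra^{-1}\la t-r\ra^{-3/4},\qquad t\ge0.
\end{equation}
Let $K_\lambda(z)=\lambda^{-3/2}K^\zeta(z/\lambda)$. By the Cauchy-Schwarz inequality and \eqref{ghost}, for $t_1\ge0$,
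\begin{equation}\label{tail}
\int_{t_1}^\infty\!\!\int|J||K_\lambda|\lesssim\lambda^{-\frac32}\Big(\int_{t_1}^\infty\frac{\|D\phi\|_{L^2}^2}{\la t/\lambda\ra^2}dt\Big)^{\frac12}\Big(\iint\frac{|\phi|^2}{\la(t-r)/\lambda\ra^{3/2}}\Big)^{\frac12}\lesssim(\lambda+t_1)^{-\frac12}.
\end{equation}
By \eqref{maxwell}, $\frac d{dt}\la F,K_\lambda\ra=\int J_i(K_\lambda)_{0i}\,dx$. With $\lambda=1$ this gives the first claim, and $G_\infty$ exists by density and the Riesz representation theorem.

Write $\zeta^E=\mathcal P\zeta^E+\nabla\kappa$, where $\kappa=\triangle^{-1}\dv\zeta^E$ satisfies $\|\kappa\|_{L^\infty}\lesssim1$. The constraints in \eqref{maxwell} then give
\begin{equation}\label{dual}
\la(F-G)(\lambda),\zeta_\lambda\ra=\la F-G,K_\lambda\ra(T)-\lambda^{-\frac12}\int J_0(\lambda,x)\kappa(x/\lambda)\,dx-\int_\lambda^T\!\!\int J_i(K_\lambda)_{0i}\,dx\,dt.
\end{equation}
The last two terms are $O(\lambda^{-1/2})$, whether $\lambda\le T$ or $\lambda>T$. This proves the bound for $G$. For $G=G_\infty$, let $T\to\infty$.
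\end{proof}

\subsection{The gauge potential}
From now on we consider a solution and a free field $G$ such that
\begin{equation}\label{H}
[F-G]_t\le Mt^{-1/8},\qquad0<t\le T^2.
\end{equation}

\begin{lem}\label{lemgauge}
Let the solution and $G$ be smooth and satisfy \eqref{H}, with $T$ large in terms of $R_0$. There is a smooth real function $\psi(\tau,y)$ such that, for $\tA=\sA-d_y\psi$ and $1\le\tau\le2T$,
\begin{gather}
\|\psi\|_{L^2(\B_0)}+\tau\|\pa_\tau\psi\|_{L^2(\B_0)}\lesssim\tau^{-1/9},\qquad\|\tA\|_{H^1(\B_1)}\lesssim\tau^{1/2},\label{g1}\\
\|\tA\|_{L^4(\B_0)}\lesssim\|\sA^G\|_{H^1(\B_1)}+\tau^{\frac12-\frac1{504}}.\label{g2}
\end{gather}
The constants depend only on $M$ and $R_0$.
\end{lem}
\begin{proof}
Let $k_\epsilon(\sigma)=-\frac1{4\pi}\chi(\sigma/\epsilon)\coth\sigma$ for $\epsilon\le1$. Then $\triangle_yk_\epsilon=\delta-m_\epsilon$ with $|m_\epsilon|\lesssim\epsilon^{-3}\mathbf 1_{\sigma\le\epsilon}$, and
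\[
\|k_\epsilon\|_{L^2}+\|\epsilon\pa_\epsilon k_\epsilon\|_{L^2}\lesssim\epsilon^{1/2},\qquad\|\nabla_yk_\epsilon\|_{L^1}\lesssim\epsilon,\qquad\|m_\epsilon\|_{L^2}\lesssim\epsilon^{-3/2}.
\]
Take $\epsilon=\tau^{-1/4}$ and define
\[
\psi(\tau,y)=\int k_\epsilon(\sigma(y,y'))\,\dv_y\sA(\tau,y')\,dH(y').
\]
Then $\dv_y\tA$ is the convolution of $\dv_y\sA$ with $m_\epsilon$. By \eqref{flux1} and Minkowski's inequality we have on $\B_2$
\[
\|\psi\|_{L^2}+\tau\|\pa_\tau\psi\|_{L^2}+\|d_y\psi\|_{L^1}\lesssim\tau^{-1/8}\ln(2\tau),\qquad\|\dv_y\tA\|_{L^2}\lesssim\tau^{3/8}\ln(2\tau).
\]
Since $d_y\tA=d_y\sA$, the bounds \eqref{g1} follow from \eqref{flux2} and \eqref{elliptic}.

Next let $\beta$ be a smooth vector field on the hyperboloid, supported in $\B_1$, with $\|\beta\|_{C^2}\le1$. Put $m(\tau)=\int(\sA-\sA^G)(\beta)\,dH$. Viewing $\beta$ as a vector in $\R^{3+1}$, we have $m(0)=0$ and
\[
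m'(s)=s\int(F-G)_{\mu\nu}(sn)\,n^\mu\beta^\nu\,dH.
\]
By \eqref{flux2}, which also applies to $G$, we have $|m'(s)|\lesssim s^{-1/2}$. For $0<\eta\le\frac12$ let $\chi_\eta$ be a cutoff equal to $1$ on $[0,1-\eta]$ and to $0$ on $[1,\infty)$, with $\|\chi_\eta\|_{C^2}\lesssim\eta^{-2}$. Up to an error $O(\eta\tau^{1/2})$, $m(\tau)$ equals
\[
\int_0^\infty\chi_\eta\Big(\frac s\tau\Big)m'(s)\,ds=\int_0^{C\tau}t\int(F-G)_{\mu\nu}(t,ty)\,\Gamma^2n^\mu\beta^\nu\chi_\eta\Big(\frac t{\Gamma\tau}\Big)dy\,dt,
\]
where we substituted $s=t/\Gamma$. The inner integral is $O(\eta^{-2}t^{-3/2}[F-G]_t)$, and $C\tau\le T^2$. So \eqref{H} gives $|m(\tau)|\lesssim\eta\tau^{1/2}+\eta^{-2}\tau^{3/8}$. We choose $\eta=\frac12\tau^{-1/24}$ and use the $L^1$ bound for $d_y\psi$. The form $\Lambda=\tA-\sA^G$ then satisfies
\[
\Big|\int\Lambda(\beta)\,dH\Big|\lesssim\tau^{\frac12-\frac1{24}},\qquad\|\Lambda\|_{H^1(\B_1)}\lesssim\tau^{\frac12}.
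\]

Let $\Lambda_\ell$ be the mollification of $\Lambda$ at a small scale $\ell$ in the coordinates $y$. The first bound gives $|\Lambda_\ell|\lesssim\ell^{-5}\tau^{\frac12-\frac1{24}}$ on $\B_0$. The second gives $\|\Lambda-\Lambda_\ell\|_{L^4(\B_0)}\lesssim\ell^{1/4}\tau^{1/2}$, by interpolation between $L^2$ and $L^6$. Taking $\ell$ to be a small multiple of $\tau^{-1/126}$ proves \eqref{g2}.
\end{proof}

\subsection{The scalar field}
The following uniform estimate is the main step of the paper.

\begin{prop}\label{key}
Let $b\in C_c^\infty(|y|<1)$ and $\W=(u_b,\pa u_b,0)$. There is a function $\omega$, depending only on $M$, $G$ and $b$, with $\omega(t)\to0$ as $t\to\infty$, such that every solution of energy at most $M$ which satisfies \eqref{H} obeys
\[
|\la\X,\W\ra(t_2)-\la\X,\W\ra(t_1)|\le\omega(t_1),\qquad1\le t_1\le t_2\le T.
\]
\end{prop}
\begin{proof}
Choose $R_0$ so that $b$ is supported in $\B_0$. We prove the estimate with
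\begin{equation}\label{omega}
\omega(t)=C\Big(t^{-\frac1{252}}+\int_{t/C}^\infty\tau^{-2}\|\sA^G\|_{H^1(\B_1)}^2d\tau\Big),\qquad C=C(M,b),
\end{equation}
which tends to zero by Lemma \ref{morawetz}. We may assume that $t_1$ is large. We may also assume that the solution and $G$ are smooth. Indeed, close approximations satisfy \eqref{H} with $2M$ in place of $M$, and both sides of the estimate pass to the limit. We work in the radial gauge, so that $D=\pa+i\sA$ and $\X=(\phi,D\phi,F)$.

\emph{Step 1: reduction to a current.} By \eqref{theta}, the products of $\sA$ with $w_b$ and $\pa w_b$ are $O(t^{-1/2})$ in $L^2$. Using \eqref{ub} and integrating by parts in $x$, we get
\[
\la\X,\W\ra=\Re\int D_t\phi\,\overline{\pa_tw_b}-\phi\,\overline{\pa_t^2w_b}\,dx+O(t^{-1/2}).
\]
For $b'_\pm=\pm i\Gamma b_\pm$, the difference $\pa_tw_b-w_{b'}$ and its time derivative are $O(t^{-1})$ in $L^2$. It therefore suffices to prove the estimate for
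\[
\Omega(t)=\int j_0\,dx,\qquad j_\mu=D_\mu\phi\,\overline w-\phi\,\overline{\pa_\mu w},\qquad w=\tau^{-3/2}e^{\pm i\tau}c(y),\quad c\in C_c^\infty(\B_0).
\]
The equation gives $\pa^\mu j_\mu=-i\sA^\mu j_\mu-\phi\,\overline{(\Box-1)w}$. Hence we have the crude bound
\begin{equation}\label{crude}
|\Omega'(t)|\lesssim t^{-1/2}.
\end{equation}

\emph{Step 2: a modified current.} With $\psi$ from Lemma \ref{lemgauge}, set
\[
\Psi=e^{i\psi}\Phi,\qquad\widetilde D=\nabla_y+i\tA,\qquad\tilde j=e^{i\psi}\big(j+i\phi\overline w\,\tA\big),
\]
where $\tA$ has no $d\tau$ component. The components of $\tau^3\tilde j$ along $\tau$ and $y$ are
\[
N=e^{i\psi\mp i\tau}(\pa_\tau\Phi\pm i\Phi)\,\overline c,\qquad V=e^{\mp i\tau}\big(\overline c\,\widetilde D\Psi-\Psi\,\overline{\widetilde Dc}\big).
\]
By \eqref{hyp}, $\pa_\tau N=i(\pa_\tau\psi)N+\tau^{-2}e^{\mp i\tau}\overline c\,(\widetilde D^2+\frac34)\Psi$. Therefore
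\[
-\tau^3\pa^\mu\tilde j_\mu=\pa_\tau N-\tau^{-2}\dv_yV=i(\pa_\tau\psi)N+\tau^{-2}e^{\mp i\tau}\Psi\,\overline{(\widetilde D^2+\tfrac34)c}.
\]
Here $N$ and $\Psi$ are bounded in $L^2(\B_0)$ by \eqref{flux1}, and $\|\widetilde D^2c\|_{L^2}\lesssim1+\|\tA\|_{H^1(\B_0)}+\|\tA\|_{L^4(\B_0)}^2$. By Lemma \ref{lemgauge}, for $1\le\tau\le2T$,
\begin{equation}\label{divj}
\int\tau^3|\pa^\mu\tilde j_\mu|\,dH\lesssim\tau^{-1-\frac1{252}}+\tau^{-2}\|\sA^G\|_{H^1(\B_1)}^2.
\end{equation}
On the support of $\tilde j$ we have $t/C\le\tau\le t$. So by \eqref{divj} the variation of $\widetilde\Omega(t)=\int\tilde j_0\,dx$ on $[t_1,2T]$ is at most $\omega(t_1)$.

\emph{Step 3: comparison on time slices.} The slice $\{t=s\}$ is the graph $\tau=s/\Gamma(y)$. By the Cauchy-Schwarz inequality and conservation of energy,
\[
|\widetilde\Omega(s)-\Omega(s)|\lesssim\|\psi(s/\Gamma,y)\|_{L^2(\B_0)}+s^{-1}\|\tA(s/\Gamma,y)\|_{L^2(\B_0)}.
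\]
Since $|\psi(s/\Gamma,y)|\le|\psi(s,y)|+\int_{s/C}^s|\pa_\tau\psi|\,d\tau$, the first term is $O(s^{-1/9})$. For the second, \eqref{g1} and Fubini's theorem give, for $t_1\le t\le T$,
\[
\int_t^{2t}\|\tA(s/\Gamma,y)\|_{L^2(\B_0)}^2\,ds\lesssim\int_{t/C}^{2t}\tau\,d\tau\lesssim t^2.
\]
So there is $s\in[t,t+t^{1/4}]$ at which the second term is $O(t^{-1/8})$. By \eqref{crude}, $|\Omega(s)-\Omega(t)|\lesssim t^{-1/4}$. Thus $|\Omega(t)-\widetilde\Omega(s)|\lesssim t^{-1/9}$. We apply this at $t=t_1$ and $t=t_2$ and conclude by Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $G=G_\infty$. By Lemma \ref{lemmax}, after enlarging $M$, \eqref{H} holds for every $T$. By that lemma and Proposition \ref{key}, $\la\X(t),\W(t)\ra$ converges for a dense set of free states $\W$, and hence for all of them. The limit is a bounded linear functional of $\W$, so it equals $\la\Y,\W\ra$ for a unique free state $\Y$. Finally,
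\[
\|\X-\Y\|_{L^2}^2=2\En-2\la\X,\Y\ra+2\En_\infty\to2\En-2\En_\infty.\qedhere
\]
\end{proof}

\subsection{Charge at infinity}
\begin{proof}[Proof of Proposition \ref{prop1}]
The current of $w_b$ is $\tau^{-3}(|b_-|^2-|b_+|^2)\,d\tau+O(t^{-4})$. By density and the strong convergence of the state, $\|J(t)-J^\infty(t)\|_{L^1}\to0$. Since $\int J_0^\infty dx=\int\rho\,dH$, this gives the charge.

Let $J^\lambda(z)=\lambda^3J(\lambda z)$. Letting $T\to\infty$ in \eqref{dual} and rescaling, we obtain
\begin{equation}\label{blow}
\la\lambda^2(F-G)(\lambda,\lambda\,\cdot),\zeta\ra=-\int J_0^\lambda(1,x)\kappa\,dx-\int_1^\infty\!\!\int J_i^\lambda K^\zeta_{0i}\,dx\,dt.
\end{equation}
As $\lambda\to\infty$, $J^\lambda\to J^\infty$ in $L^\infty([1,\infty);L^1)$. By \eqref{tail}, the part $t\ge t_1$ of the last integral is $O(t_1^{-1/2})$ uniformly in $\lambda$. So the limit is the right side of \eqref{blow} with $J^\infty$ in place of $J^\lambda$.

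On the other hand, $\la F^n,K^\zeta\ra(t)=O_n(t^{-3/4})$ by \eqref{Fn} and \eqref{Kdecay}. The computation leading to \eqref{dual} thus shows that $\la F^n(1),\zeta\ra$ is the right side of \eqref{blow} with $J^n$ in place of $J^\lambda$. We integrate this against $\rho\,dH$. Fubini's theorem applies because $\int_1^\infty|K^\zeta(t,ty)|\,dt\lesssim\ln(2\Gamma)$. Hence the limit is $\la F^C(1),\zeta\ra$.
\end{proof}

\section{Scattering from infinity}
\subsection{Prescribing the state at a finite time}
\begin{lem}\label{schauder}
Let $b\in C_c^\infty(|y|<1)$, let $G$ be a free Maxwell field of finite energy, and let $\Y_b=(u_b,\pa u_b,G)$. For all large $T$ there is a finite energy solution with $\|\X(T)-\Y_b(T)\|_{L^2}\le C(b,G)\,T^{-1/2}$.
\end{lem}
\begin{proof}
Let $\En_b$ be the energy of $\Y_b$. With $C_0$ from \eqref{theta}, let $\mathcal K$ be the set of real functions $\theta$ on $\{r<T\}$ such that
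\[
\|\theta\|_{L^6}+\|\nabla\theta\|_{L^2}\le C_0T\sqrt{\En_b+1}.
\]
It is convex, and compact in $L^2(r<T)$. For $\theta\in\mathcal K$ we pose the following data at time $T$. The field $\bA$ is the divergence-free potential of the magnetic part of $G(T)$, and
\[
\phi=e^{-i\theta}w_b,\qquad D_t\phi=e^{-i\theta}\pa_tw_b,\qquad E_i=G_{0i}+\pa_i\triangle^{-1}\Im(w_b\overline{\pa_tw_b}).
\]
The constraints hold, and $\|(F-G)(T)\|_{L^2}\lesssim\|w_b\pa_tw_b\|_{L^{6/5}}\lesssim T^{-1/2}$. Moreover
\[
e^{i\theta}D_i\phi-\pa_iw_b=i(A_i-\pa_i\theta)w_b
\]
is $O(T\cdot T^{-3/2})$ in $L^2$. With \eqref{ub} we get, uniformly in $\theta\in\mathcal K$,
\begin{equation}\label{close}
\|(e^{i\theta}\phi,e^{i\theta}D\phi,F)(T)-\Y_b(T)\|_{L^2}\le C(b,G)\,T^{-1/2}.
\end{equation}
For large $T$ the solution with these data therefore has energy at most $\En_b+1$. By \eqref{theta}, the restriction of its phase $\Theta(T)$ to $\{r<T\}$ lies in $\mathcal K$.

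If $\theta_k\to\theta$ in $\mathcal K$, the corresponding data converge weakly. So the map $\theta\mapsto\Theta(T)$ is continuous by Lemma \ref{weak}, and by Schauder's theorem it has a fixed point. At a fixed point, \eqref{close} is the required estimate.
\end{proof}

\subsection{Taking the limit}
\begin{proof}[Proof of Theorem \ref{thm2}]
Choose $b_k\in C_c^\infty$ converging to $(a_+,a_-)$ in $L^2(\Gamma dH)$. By Lemma \ref{schauder} there are times $T_k\to\infty$ and solutions with
\[
\|\X_k(T_k)-\Y_{b_k}(T_k)\|_{L^2}\le T_k^{-1/4}.
\]
In particular $\|\X_k(T_k)-\Y(T_k)\|_{L^2}\to0$, and the energies tend to $\En_\infty$. By Lemma \ref{lemmax},
\[
[F_k-G]_t\lesssim\min\big(1,\,t^{-1/2}+T_k^{-1/4}\big)\lesssim t^{-1/8},\qquad0<t\le T_k^2.
\]
So \eqref{H} holds for $T=T_k$, with $G$ and $M$ independent of $k$.

Fix $\W=(u_b,\pa u_b,K^\zeta)$ with $b,\zeta\in C_c^\infty$. The pairing $\la\Y,\W\ra$ is constant in time. Hence Lemma \ref{lemmax} and Proposition \ref{key} give, for $1\le t\le T_k$,
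\[
|\la\X_k-\Y,\W\ra(t)|\le|\la\X_k-\Y,\W\ra(T_k)|+\omega(t)+C_\zeta t^{-1/2}.
\]
Pass to a subsequence along which the Cauchy data at $t=0$ converge weakly. By Lemma \ref{weak} there is a finite energy solution with $\X_k(t)\rightharpoonup\X(t)$ for all $t$. It satisfies $\En\le\En_\infty$ and
\[
|\la\X-\Y,\W\ra(t)|\le\omega(t)+C_\zeta t^{-1/2}\to0.
\]
Such $\W$ are dense, so $\Y$ is the free state which Theorem \ref{thm1} assigns to this solution. That theorem gives $\lim\|\X-\Y\|_{L^2}^2=2(\En-\En_\infty)\le0$.
\end{proof}

\subsection{Estimates of the explicit profile}
The rest of the paper proves Theorem \ref{thm3}. We take $t\ge2$, and constants depend only on $C_*$. Put $D^{(0)}=\pa+i\az$, $F^{(0)}=G+F^C$, and
\[
p=D^{(0)}\phiz,\qquad R=(D^{(0)})^\mu p_\mu-\phiz,\qquad R'_\mu=\Im(\phiz\overline{p_\mu})-J^\infty_\mu.
\]
These three quantities are supported in $r\le t$. Let $L_i=\pa_i+(x_i/t)\pa_t$, which is tangent to the hyperboloids.

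\begin{lem}\label{approx}
We have
\begin{gather*}
|F^{(0)}|\lesssim t^{-1}\la t-r\ra^{-1},\qquad|\phiz|+|p|\lesssim t^{-3/2},\qquad|p(L_i)|\lesssim t^{-2},\\
|R'|\lesssim t^{-4}\ln t,\qquad\|R\|_{L^2}\lesssim t^{-5/3}(\ln t)^2.
\end{gather*}
\end{lem}
\begin{proof}
Since $|\rho|\lesssim\Gamma^{-7}$, \eqref{Fn} gives $|F^C|\lesssim\int_{|y|<1}|x-ty|^{-2}dy\lesssim(t+r)^{-2}$. This proves the first bound.

The other bounds are gauge invariant. We apply the gauge transformation $\Theta[A^{Lin}]-U\ln\tau$. By \eqref{ACin}, inside the cone the profile becomes
\[
\sA^0=\sA^G+\ln\tau\,d_yU+\beta^C,\qquad\tau^{-3/2}(e^{i\tau}c_++e^{-i\tau}c_-),\qquad c_\pm=\chi(\Gamma^2/\tau)a_\pm.
\]
As $\rho\in L^1\cap L^\infty$, the quantities $U$, $|d_yU|_h$ and $|\beta^C|_h$ are bounded. A boost with factor $\Gamma$ enlarges a $2$-form at most by $C\Gamma$, so $|\pa_\tau\sA^G|_h\lesssim\tau\Gamma|G|\lesssim\Gamma\tau\la\tau\ra^{-2}$. On the support of $c_\pm$ we have $\Gamma^3\le t$ and $1\le\tau\le t$. There we obtain, using \eqref{klein},
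\[
|\sA^0|_h\lesssim\Gamma\ln t,\qquad|\dv_y\sA^0|\lesssim\ln t,\qquad|c_\pm|+\Gamma^{-1}|\nabla_yc_\pm|_h+\Gamma^{-2}|\triangle_yc_\pm|\lesssim\Gamma^{-7/2}.
\]
Each $\pa_\tau$ applied to $c_\pm$ gains a factor $\tau^{-1}$ and restricts the support to $\Gamma^2\sim\tau$. The computation behind \eqref{hyp} gives
\[
R=\tau^{-\frac32}\sum_\pm e^{\pm i\tau}\Big(\mp2i\pa_\tau-\pa_\tau^2+\tau^{-2}\big((\nabla_y+i\sA^0)^2+\tfrac34\big)\Big)c_\pm=O\big(t^{-\frac72}\Gamma^2(\ln t)^2\big).
\]
At time $t$ the set $\{\Gamma\sim2^k\}$ has volume $O(t^32^{-2k})$. Summing over $2^k\lesssim t^{1/3}$ gives the bound for $R$.

Write $p=p_\tau d\tau+p^{tan}$. The Cartesian components of $d\tau$ are $O(\Gamma)$, and those of $p^{tan}$ are $O(\Gamma\tau^{-1}|p^{tan}|_h)$. Hence
\[
|\phiz|+|p_\tau|\lesssim t^{-3/2}\Gamma^{-2},\qquad|p^{tan}|\lesssim t^{-5/2}\Gamma\ln t,
\]
which gives the bounds for $\phiz$ and $p$. Finally $R'=(\chi^2-1)J^\infty+\Im(\phiz\overline{p^{tan}})$, and $|J^\infty|\lesssim t^{-3}\Gamma^{-3}\lesssim t^{-4}$ wherever $\chi\ne1$.
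\end{proof}

\subsection{Backward energy estimate}
We now transform $(\az,\phiz)$ to the Coulomb gauge on $\{t>0\}$, keeping the notation. The profile remains smooth inside the cone, by elliptic regularity and the homogeneity of $F^C$. For a finite energy solution set
\[
v=A-\az,\quad f=dv,\quad w=\phi-\phiz,\quad\varpi=D\phi-p,\qquad Z(t)=\|(w,\varpi,f)(t)\|_{L^2}.
\]
Both potentials are in the Coulomb gauge, so
\begin{equation}\label{vf}
|\hat v(t,\xi)|\le|\xi|^{-1}|\hat f(t,\xi)|,\qquad\|v\|_{L^2(r<t)}\lesssim t\|v\|_{L^6}\lesssim t\|f\|_{L^2}.
\end{equation}
The field $f$ solves \eqref{maxwell} with the conserved current
\begin{equation}\label{j}
j=J-J^\infty=j^{q}+j^{l},\qquad j^q=\Im(w\overline\varpi),\qquad j^l=\Im(\phiz\overline\varpi+w\overline p)+R'.
\end{equation}

\begin{lem}\label{relative}
For $2\le t\le T$,
\[
Z(t)\lesssim Z(T)+t^{-2/3}(\ln t)^2+\int_t^Ts^{-3/2}\|v(s)\|_{L^2(r<s)}\,ds.
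\]
\end{lem}
\begin{proof}
It suffices to consider smooth solutions. We have
\begin{gather*}
D_\mu w=\varpi_\mu-iv_\mu\phiz,\qquad D^\mu\varpi_\mu=w-R-iv^\mu p_\mu,\\
D_0\varpi_i-D_i\varpi_0=if_{0i}w+iF^{(0)}_{0i}w+if_{0i}\phiz-i(v_0p_i-v_ip_0).
\end{gather*}
Write $f=(f^E,f^B)$. Let $e=\frac12(|w|^2+|\varpi|^2+|f|^2)$ and $P_i=\Re(\varpi_i\overline{\varpi_0})+(f^E\times f^B)_i$, so that $|P|\le e-\frac12|w|^2$. In $\pa_te$ the cubic terms $\Re(if_{0i}w\overline{\varpi_i})$ and $f_{0i}j_i^q$ cancel. This leaves
\[
|\pa_te-\dv P|\lesssim|F^{(0)}||w||\varpi|+(|\phiz|+|p|)(|v|+|f|)(|w|+|\varpi|)+|R||\varpi|+|R'||f|.
\]
We multiply by $m=2+\arctan(t-r)$, which produces a term at least $\frac12\la t-r\ra^{-2}|w|^2$. By Lemma \ref{approx}, this absorbs $|F^{(0)}||w||\varpi|$ at the cost of $Ct^{-2}|\varpi|^2$. Thus
\[
-\frac d{dt}\int me\,dx\le Ct^{-3/2}Z^2+CZ\big(t^{-3/2}\|v\|_{L^2(r<t)}+t^{-5/3}(\ln t)^2\big).
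\]
Since $\int me\,dx\sim Z^2$ and $t^{-3/2}$ is integrable, Gr\"onwall's inequality gives the claim.
\end{proof}

Now take the solution whose data at time $T$ are
\[
\phi=\phiz,\qquad D_t\phi=p_0,\qquad A_i=\az_i,\qquad E_i=F^{(0)}_{0i}+\pa_i\triangle^{-1}R'_0.
\]
These satisfy the constraints. At time $T$ we have $w=0$, $\varpi=0$, $j=R'$, and $Z(T)\lesssim\|R'\|_{L^{6/5}}\lesssim T^{-3/2}\ln T$. The next lemma improves on \eqref{vf} by a power of $t$, and takes the place of a smallness assumption.

\begin{lem}\label{gain}
If $Z(s)\le s^{-5/8}$ for $t\le s\le T$, then $\|v(t)\|_{L^2(r<t)}\lesssim t^{-1/6}$.
\end{lem}
\begin{proof}
By \eqref{j} and Lemma \ref{approx},
\begin{equation}\label{jb}
\|j^q(s)\|_{L^1}\le s^{-5/4},\qquad\|j^l(s)\|_{L^2}\lesssim s^{-17/8}.
\end{equation}
Duhamel's formula for \eqref{maxwell} reads
\begin{equation}\label{duh}
\hat f(t,\xi)=e^{(t-T)\mathcal M}\hat f(T,\xi)-\int_t^Te^{(t-s)\mathcal M}\big(\hat{\mathbf j}(s,\xi),0\big)\,ds,
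\end{equation}
where $\mathcal M(\xi)$ is a skew-Hermitian matrix of norm $|\xi|$. Put $\lambda=t^{-23/24}$.

\emph{High frequencies.} By \eqref{jb} and \eqref{duh}, $\hat f(t)$ is the sum of a term which is $O(t^{-9/8})$ in $L^2$ and a term which is $O(t^{-1/4})$ in $L^\infty$. We use this for $\lambda\le|\xi|\le1$, and the bound on $Z$ for $|\xi|\ge1$. By \eqref{vf},
\[
\|\hat v(t)\|_{L^2(|\xi|\ge\lambda)}\lesssim\lambda^{-1}t^{-9/8}+t^{-1/4}+t^{-5/8}\lesssim t^{-1/6}.
\]
By \eqref{vf} applied to the remaining frequencies, it is enough to prove
\begin{equation}\label{low}
\|\hat f(t)\|_{L^2(|\xi|\le\lambda)}\lesssim t^{-7/6}.
\end{equation}

\emph{Weak bounds for the current.} Since $\varpi=Dw+iv\phiz$ and $D\phiz=p+iv\phiz$,
\[
\Im\big(\phiz\overline{\varpi(L_i)}\big)=L_i\Im(\phiz\overline w)+O\big(|p(L_i)||w|+|v||\phiz|(|\phiz|+|w|)\big).
\]
By Lemma \ref{approx}, \eqref{vf} and \eqref{jb}, it follows that $j(L_i)-L_i\Im(\phiz\overline w)$ is $O(s^{-1}\ln s)$ in $L^1(r\le2s)$. Also $\|\phiz w\|_{L^1}\lesssim s^{-5/8}$. Let $\zeta(s,x)$ be supported in $r\le2s$, with $|\zeta|+s|\pa\zeta|\le s^{-1}$. Integrating by parts in $L_i$ gives
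\begin{equation}\label{w1}
\Big|\int_{s_1}^{s_2}\!\!\int j(L_i)\,\zeta\,dx\,ds\Big|\lesssim s_1^{-1}\ln s_1,\qquad t\le s_1\le s_2\le T.
\end{equation}
For $g\in C_c^2(|y|<2)$, conservation of $j$ gives
\[
\frac d{ds}\int j_0\,g(x/s)\,dx=-s^{-1}\int j(L_i)\,(\pa_ig)(x/s)\,dx.
\]
We integrate from $s$ to $T$, and use \eqref{w1} and $\|j(T)\|_{L^1}\lesssim T^{-1}\ln T$. This yields
\begin{equation}\label{w2}
\Big|\int j_0(s,x)\,g(x/s)\,dx\Big|\lesssim\|g\|_{C^2}\,s^{-1}\ln s.
\end{equation}

\emph{Low frequencies.} Let $|\xi|\le\lambda$, and split the integral in \eqref{duh} at $t'=\min(T,t^{25/24})$. For $s\le t'$ we have $s|\xi|\le t^{1/12}$. Take $\eta\in C_c^\infty(|y|<2)$ equal to $1$ for $|y|\le1$, and write, with $y=x/s$,
\[
j_i=\eta\,j(L_i)-\eta\,y_ij_0+(1-\eta)j_i^q.
\]
We test each term against the entries of $e^{-ix\cdot\xi}e^{(t-s)\mathcal M}$ and integrate over $[t,t']$. By \eqref{w1}, \eqref{w2} and \eqref{jb} respectively, the three contributions are $O(t^{1/8}\ln t)$, $O(t^{1/6}(\ln t)^2)$ and $O(1)$. Their norm in $L^2(|\xi|\le\lambda)$ is therefore $O(\lambda^{3/2}t^{1/4})=O(t^{-19/16})$.

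If $t'<T$, the integral over $[t',T]$ contributes $O(t^{-75/64}+\lambda^{3/2})$ by \eqref{jb}. The first term in \eqref{duh} contributes $O(t^{-3/2}\ln t)$. All of these are $O(t^{-7/6})$, which proves \eqref{low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
If $Z(s)\le s^{-5/8}$ on $[t,T]$, then Lemmas \ref{relative} and \ref{gain} give $Z(s)\le C_1s^{-2/3}(\ln s)^2$ on $[t,T]$, with $C_1$ depending only on $C_*$. Choose $t_0$ so that this is at most $\frac12s^{-5/8}$ for $s\ge t_0$. By continuity, for all large $T$,
\[
Z(t)\le C_1t^{-2/3}(\ln t)^2,\qquad t_0\le t\le T.
\]
In particular the energies are bounded uniformly in $T$. Take a sequence $T\to\infty$ along which the Cauchy data at $t_0$ converge weakly. By Lemma \ref{weak} and weak lower semicontinuity, the limiting solution satisfies the same bound for all $t\ge t_0$. For $2\le t\le t_0$ the bound follows, with a larger constant, from conservation of energy. Finally $\|\nabla v\|_{L^2}\le Z$ by \eqref{vf}. We undo the gauge transformation of the profile and apply the same transformation to the solution. This changes neither $v$ nor $Z$, and the theorem follows.
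\end{proof}

\end{document}
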